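\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\MM}{\mathbb M^{n\times n}}
\newcommand{\Mp}{\mathbb M_+}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wup}{\mathrm W^{1,p}}
\newcommand{\lp}{\mathrm L^p}
\newcommand{\dx}{\,dx}
\newcommand{\ov}{\overline}

\title{Homogenization of impenetrable elastic media\\
and applications to the existence of minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is concerned with the asymptotic description of nonlinearly elastic
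bodies whose deformations may neither reverse orientation nor make matter
interpenetrate. If the body occupies $\Omega\subset\R^n$ and has a periodic
structure at scale $\e$, its energy is
\begin{equation}\label{en}
J_\e(u)=\int_\Omega W\Bigl(\frac x\e,Du\Bigr)\dx ,
\end{equation}
and a realistic stored-energy function must satisfy
\begin{equation}\label{det}
W(y,F)=+\infty\ \hbox{ if }\det F\le0,\qquad
W(y,F)\to+\infty\ \hbox{ as }\det F\to0^+ .
\end{equation}

The homogenization theorem of Braides \cite{Br} and M\"uller \cite{Mu} assumes
$W\le\beta(1+|F|^p)$, which excludes (\ref{det}). So does its development by
Ansini and Braides \cite{AB} for oscillating boundaries and thin films. The
reason can be seen in the direct method of $\Gamma$-convergence as set out in
\cite[Section 3]{AB}. Its key step is the \emph{fundamental estimate}, in which
two deformations are joined by forming $\varphi u+(1-\varphi)v$ with a cut-off
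function $\varphi$. This operation does not preserve the sign of the Jacobian.
The same obstacle is met in the first of Ball's open problems in elasticity
\cite{B02}, which asks for the existence of minimizers when $W$ is quasiconvex
and satisfies (\ref{det}). For polyconvex $W$ existence is classical
\cite{B77,B81}, but polyconvexity is not preserved by homogenization (see
\cite{BD}).

Several partial results are known. Unbounded integrands have been homogenized
under convex or Orlicz growth conditions (see \cite{DG,APS}), which do not cover
(\ref{det}). Conti and Dolzmann \cite{CD} obtained an upper bound for the
relaxation under determinant constraints, and showed that it is sharp when the
relaxed density is polyconvex. Ruf and Sch\"affner \cite{RS} proved an upper
bound for the homogenization of incompressible materials. Orientation-preserving
sequences have been described for $p<n$ by Koumatos, Rindler and Wiedemann
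\cite{KRW}. In the plane, boundary values have been matched for uniformly
bi-Lipschitz or uniformly quasiconformal sequences \cite{BKr,BKa}. The lack of a
fundamental estimate is still a reason for penalizing changes of orientation
instead of forbidding them, as in the work of Li and Kohn \cite{LK}.

We prove a fundamental estimate compatible with (\ref{det}) in dimensions $n=2$
and $n=3$. We consider densities with
$$
\gamma\Phi(F)-\beta\le W(y,F)\le\beta\Phi(F),
$$
where $\Phi$ is quasiconvex and satisfies two standard hypotheses: the
coerciveness used by Ball \cite{B81} to obtain invertible minimizers, and a
control of the stress by the energy (Definition \ref{gauge}). A model in
dimension three is
\begin{equation}\label{model}
\Phi(F)=1+|F|^a+|\mathrm{cof}\,F|^b+(\det F)^{-s},\qquad
a>3,\quad b,s>0,\quad\frac3b+\frac2s<1 .
\end{equation}
The main result, Theorem \ref{main}, states that this class of integral
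functionals is compact for $\Gamma$-convergence, and that recovery sequences
preserve boundary values and global injectivity. It has two principal
consequences. First, the functionals (\ref{en}) $\Gamma$-converge to
$\int_\Omega W_{\rm hom}(Du)\dx$, where
\begin{equation}\label{whom}
W_{\rm hom}(F)=\inf_{k\in\mathbb N}\inf\Bigl\{\frac1{k^n}\int_{(0,k)^n}
W(y,F+Dv)\,dy:\ v\in\wup_0((0,k)^n;\R^n)\Bigr\}.
\end{equation}
Second, for a homogeneous $W$ satisfying the two hypotheses, quasiconvexity is
necessary and sufficient for weak lower semicontinuity, and it implies the
existence of minimizers. This solves Ball's problem for such energies.
Quasiconvexity is meant throughout in the sense of Ball and Murat \cite{BM};
that is, it is tested on all maps of finite energy.

The fundamental estimate joins a map $h$, uniformly close to the identity, to the
identity itself. It is obtained in two steps.

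(1) (Extension from a shell) If $h$ is given on a spherical shell, we extend it to
the ball with a bound on the energy. We collapse a sphere to a point in the
reference configuration, and its image to a point in the deformed one. The
distortion of the collapsing maps is unbounded, but it is estimated by means of
the sphere theorem and of normal surfaces. By collapsing at a doubly exponential
rate we confine this distortion to so small a volume that its cost is finite.

(2) (Joining across a hyperplane) We pull $h$ back by an immersion of a
perforated half-space. This produces smaller and smaller copies of $h$, which
attain the identity on the boundary. The holes are then filled by step (1).

The idea of pulling back by an immersion and then filling a hole is due to Kirby
\cite{Ki}. Sullivan \cite{Su} used hyperbolic geometry to make it work for
bi-Lipschitz and quasiconformal maps (see also \cite{TV}), and step (2) is a
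variant of his construction. In those works holes are filled by formulas which
compose $h$ with $h^{-1}$, and such compositions do not preserve integral bounds.
In step (1) the map $h$ appears only once, and for this reason a bound on its
energy suffices.

We do not treat incompressible materials, weaker coerciveness, or $n\ge4$. We
also do not know whether it would be enough to test quasiconvexity on Lipschitz
maps.

\section{Notation and Preliminaries}

Throughout, $n\in\{2,3\}$ and $p>n$. We write $x=(x_\alpha,x_n)$, denote open
balls by $B_r(x)$ and $B_r=B_r(0)$, and set $A_{r,R}=\{r<|x|<R\}$. The set of
matrices in $\MM$ with positive determinant is $\Mp$. The operator norm is $|F|$,
and for invertible $F$ we set
$$
\|F\|=\max\{|F|,|F^{-1}|\}.
$$
The letters $c,C$ denote positive constants which may change from line to line.
Unless otherwise stated they depend only on $n$, $p$ and $\Phi$.

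\begin{definition}\label{gauge}
A \emph{growth function} is a Borel function $\Phi:\MM\to[1,+\infty]$, finite
exactly on $\Mp$, such that
\begin{gather}
|F|^p+|F^{-1}|^p\det F\le C\,\Phi(F),\label{G1}\\
\Phi(PFQ)\le C\,\Phi(F)\label{G2}
\end{gather}
for all $F\in\Mp$ and all $P,Q$ in a neighbourhood of the identity matrix.

A Borel function $W:\MM\to[0,+\infty]$ is \emph{quasiconvex} if
$\int_{B_1}W(F+Dv)\dx\ge|B_1|W(F)$ for all $F\in\MM$ and
$v\in\wup_0(B_1;\R^n)$.
\end{definition}

\begin{example}
Since $|F^{-1}|^p\det F=|\mathrm{cof}\,F|^p(\det F)^{1-p}$, Young's inequality
shows that (\ref{model}) is a growth function for some $p>3$. For $n=2$ the same
holds, with some $p>2$, for $1+|F|^a+(\det F)^{-s}$ if $a,s>0$ and $2/a+1/s<1$.
These functions are polyconvex, hence quasiconvex. By Gronwall's lemma,
$\Phi=1+W$ satisfies (\ref{G2}) whenever $W\in C^1(\Mp)$ obeys the conditions
$|DW(F)F^T|+|F^TDW(F)|\le C(1+W(F))$ of \cite{B02}.
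\end{example}

We now fix a growth function $\Phi$. By polar decomposition, every $P\in\Mp$ is a
product of at most $C(1+\log\|P\|)$ matrices from the neighbourhood in
(\ref{G2}). Hence there is $q>0$ such that
\begin{equation}\label{poly}
\Phi(PFQ)\le C\|P\|^q\|Q\|^q\,\Phi(F)\qquad\hbox{for all }P,F,Q\in\Mp .
\end{equation}
In particular $\Phi$ is locally bounded on $\Mp$. Moreover, (\ref{G1}) gives
\begin{equation}\label{blow}
\Phi(F)\ge c\,(\det F)^{1-p/n}\qquad\hbox{on }\Mp .
\end{equation}

We set $E(u,U)=\int_U\Phi(Du)\dx$, and say that $u$ has \emph{finite energy} on a
bounded open set $U$ if $u\in\wup(U;\R^n)$ and $E(u,U)<+\infty$. Such a map is
continuous, is differentiable a.e., and satisfies the area formula. Since
$\det Du>0$ a.e., preimages of null sets are null, and the degree of $u$, where
defined, is a.e.\ equal to the number of preimages (see \cite{FG}). The chain
rule therefore holds when $u$ is composed on either side with a locally
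bi-Lipschitz map.

The following is a local form of the invertibility theorem of \cite{B81}.

\begin{proposition}\label{inv}
Let $u$ have finite energy on $U$. Let $V$ be an open set such that
$u:u^{-1}(V)\to V$ is proper and has degree one at every point. Then this map is
a homeomorphism, its inverse $v$ belongs to $\wup(V;\R^n)$, and
$\int_V|Dv|^p\,dy\le C\,E(u,U)$.
\end{proposition}

\begin{proof}
The map is onto, and almost every $y\in V$ has exactly one preimage $v(y)$. If
$\zeta\in C_c^\infty(V;\R^n)$, then $\zeta\circ u$ has compact support in $U$.
The area formula and Piola's identity give
\begin{align*}
\int_Vv\,\mathrm{div}\,\zeta\,dy&=\int_Ux\,(\mathrm{div}\,\zeta)(u)\det Du\dx\\
&=-\int_U(\mathrm{adj}\,Du)\,\zeta(u)\dx=-\int_V\bigl(Du(v)\bigr)^{-1}\zeta\,dy .
\end{align*}
Thus $Dv=(Du)^{-1}\circ v$, and the estimate follows from (\ref{G1}). The
continuous representative of $v$ satisfies $v(u(x))=x$ almost everywhere in the
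open set $u^{-1}(V)$, hence everywhere in it.
\end{proof}

\begin{remark}\label{rem}
(a) Let $v$ have finite energy on a ball $B$, and let $u\in C(\ov B;\R^n)$ agree
with $v$ on $\partial B$. Then $v(\ov B)\subset u(\ov B)$. Indeed, $v$ has degree
zero outside $u(\ov B)$, so the open set $\{x\in B:v(x)\notin u(\ov B)\}$ is
mapped into a null set and must be empty.

(b) A locally uniform limit of injective maps $u_j$ with $E(u_j,U)\le M$ is
injective. Indeed, let $\ov B_r(x)\subset U$ and let $t$ be the distance from
$u_j(x)$ to $u_j(\partial B_r(x))$. Then $B_t(u_j(x))\subset u_j(B_r(x))$.
Proposition \ref{inv} and Morrey's inequality on this ball give
$r\le CM^{1/p}t^{1-n/p}$. This bounds $|u_j(y)-u_j(x)|$ from below for
$y\notin B_r(x)$, uniformly in $j$.
\end{remark}

A sequence $(J_j)$ \emph{$\Gamma$-converges} to $J_0$ in $\lp$ if
$J_0(u)\le\liminf_jJ_j(u_j)$ whenever $u_j\to u$ in $\lp$, and if every $u$ has a
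\emph{recovery sequence}, that is, $u_j\to u$ with $J_j(u_j)\to J_0(u)$. We refer
to \cite{BD} for the general theory.

\section{Extension from a spherical shell}

In this section we carry out step (1). The extension theorem is stated and proved
at the end, after a topological result which does not involve the energy.

\subsection{An auxiliary problem. Cells of polynomial distortion}

We use three classical results.

\smallskip
(S) \emph{The sphere theorem} \cite[Theorem 4.12]{He}. Let $g$ be a
piecewise-linear map in general position from $S^2$ to an open set
$O\subset\R^3$, not null-homotopic in $O$. Let $U\subset O$ be a neighbourhood of
the image of its singular set. Then $g(S^2)\cup U$ contains an embedded
piecewise-linear sphere which is not null-homotopic in $O$. (The alternative of a
projective plane cannot occur in $\R^3$.)

\smallskip
(N) \emph{Kneser--Haken normalization} \cite[Section 3.3]{Ma}. Fix a
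triangulation of $\R^3$. The \emph{weight} of a surface in general position is
the number of its points on the edges. The surface is \emph{normal} if it meets
each tetrahedron in disjoint discs, each of them either a triangle cutting off a
vertex or a quadrilateral separating two pairs of vertices. By isotopies and
surgeries along discs, every embedded sphere in general position can be changed
into a disjoint union of normal spheres and of spheres inside single tetrahedra.
These moves do not increase the weight, and they take place in the tetrahedra
which meet the given sphere.

\smallskip
(P) \emph{Grid drawings} \cite{FPP}. A simplicial triangulation of $S^2$ with $w$
vertices, with one open face removed, is isomorphic to a rectilinear
triangulation of a plane triangle with all vertices in $\{0,\dots,2w\}^2$.

\begin{proposition}\label{cell}
Let $N\ge2$ and $K\subset V\subset B_N$, where $K$ is compact and connected, and
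$V$ is open with connected complement. Suppose that there is an $N$-Lipschitz map
$g:S^{n-1}\to\R^n$ whose image has distance at least $1/N$ from
$K\cup(\R^n\setminus V)$, and whose winding number about $K$ is not zero. Then
there is a bi-Lipschitz embedding $G:\ov B_2\to V$ such that
$$
K\subset G(B_1),\qquad\|DG\|\le N^C\quad\hbox{a.e.},
$$
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
In Steps 1 and 2 we construct a \emph{collar}: a bi-Lipschitz embedding
\begin{equation}\label{collar}
e:\ov A_{1,2}\to V\setminus K,\qquad\|De\|\le N^C\quad\hbox{a.e.},
\end{equation}
whose image surrounds $K$, with $e(\partial B_1)$ as inner boundary. Fix
$x_0\in K$ and set $\ell=1/(100N)$.

If $n=2$ this is elementary. Approximate $g$ by a closed edge path of the grid
$\ell\Z^2$ and decompose the path into simple cycles. One of them winds around
$x_0$. It has at most $N^C$ edges, and its $\ell/4$-neighbourhood in the maximum
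norm is a collar. In Steps 1 and 2 we therefore take $n=3$.

\smallskip
\emph{Step 1: a normal sphere of polynomial weight.}
Triangulate $\R^3$ periodically by cutting each cube of side $\ell$ into six
tetrahedra. Interpolate $g$ on a triangulation of $S^2$ of mesh at most $\ell/N$,
with at most $N^C$ faces, and perturb the images of the vertices generically. The
resulting map $g_1$ is in general position and is within $3\ell$ of $g$. It
crosses the edges of the tetrahedra transversally in at most $N^C$ points, and the
image of its singular set misses these edges.

Apply (S) in $O=\R^3\setminus\{x_0\}$, with $U$ a small neighbourhood which misses
the edges. We get an embedded sphere of weight at most $N^C$ which encloses $x_0$.
Put it in general position without changing its weight, and apply (N). All the
tetrahedra involved lie in $V\setminus K$, so the moves preserve the total winding
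number about $x_0$ modulo $2$. Hence one of the resulting spheres encloses $x_0$.
This sphere $\Sigma$ is normal and has weight $w\le N^C$.

\smallskip
\emph{Step 2: the collar.}
We straighten $\Sigma$ as follows. On each edge, place its points, in their given
order, among those which divide the edge into $w+1$ equal parts. Replace each
normal triangle by the flat triangle with these vertices. Replace each
quadrilateral by two flat triangles, using corresponding diagonals for parallel
quadrilaterals.

Whatever the positions of the points on the edges, this replacement keeps a normal
surface embedded. Indeed, the plane of a normal triangle misses the other discs of
its tetrahedron. For two parallel quadrilaterals, corresponding halves are
separated by the plane of one of them, and opposite halves by a plane through an
edge of the tetrahedron and an end of a diagonal.

At each vertex $v$ of $\Sigma$ let $\xi(v)$ be the vector which points out of
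$\Sigma$ along the edge through $v$, and whose length is $1/(3w+3)$ times that of
the edge. Extend $\xi$ affinely to the faces of $\Sigma$, and set
$$
e_0(x,t)=x+t\,\xi(x),\qquad x\in\Sigma,\quad|t|\le1 .
$$
For $t\ne t'$, the union of $e_0(\Sigma,t)$ and $e_0(\Sigma,t')$ is a straightened
normal surface made of two parallel copies of $\Sigma$. Hence $e_0$ is injective.

Let $\Delta$ be a face of $e_0(\Sigma,t)$, contained in a tetrahedron $T$. The
three edges of $T$ which carry the vertices of $\Delta$ form a spanning tree. Root
this tree at any vertex $a$ of $T$. The matrix of barycentric coordinates of $a$
and of the vertices of $\Delta$ is then triangular, with diagonal entries at least
$2/(3w+3)$. So the tetrahedron with base $\Delta$ and apex $a$ has volume at least
$N^{-C}$. It follows that the area of $\Delta$, and the distances of all vertices
of $T$ from its plane, are at least $N^{-C}$. The three vectors $\xi(v)$ belonging
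to $\Delta$ point to the same side of that plane. Their convex combinations thus
have normal component at least $N^{-C}$. Consequently $|\det De_0|\ge N^{-C}$ and
$|De_0|\le N^C$, which gives $\|De_0\|\le N^C$.

By (P), $\Sigma$ is mapped onto the double of a plane triangle by a homeomorphism
which is affine on each face. The image faces have area at least $1/2$ and diameter
at most $3w$. Hence $\Sigma$ has a parametrization by $S^2$ whose derivative and
inverse derivative are bounded by $N^C$. Composing it with $e_0$ we obtain
(\ref{collar}).

\smallskip
\emph{Step 3: from the collar to the cell.}
We follow Brown's proof of the Schoenflies theorem \cite{Bro}, keeping track of
the constants. In this step, balls and derivatives refer to the unit round metric
of $\Sp=\R^n\cup\{\infty\}$. On $B_N$ this differs from the Euclidean metric by a
factor at most $N^C$. We use the following observation twice.

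\smallskip
$(*)$ If $B_{2r}(a)$ and $B_{r'}(b)$ are disjoint and $r,r'\ge N^{-C}$, there is a
diffeomorphism $\mu$ of $\Sp$ with $\|D\mu\|\le N^{C'}$ which is the identity on
$B_r(a)$ and maps $\Sp\setminus B_{r'}(b)$ into $B_{2r}(a)$.

\smallskip\noindent
To obtain $\mu$, project stereographically from $b$ and contract radially towards
the image of $B_r(a)$.

The complement of $e(A_{1,2})$ in $\Sp$ has an inner component $Y\supset K$ and an
outer component $Z\supset\Sp\setminus V$. Let $y,z$ be opposite poles of $\Sp$.
Define $\varphi:\Sp\to\Sp$ by sending $Y$ to $y$, $Z$ to $z$, and $e(t\vartheta)$,
for $|\vartheta|=1$, to the point at distance $\pi(t-1)$ from $y$ in the direction
$\vartheta$. Then $\varphi$ is $N^C$-Lipschitz, and it is invertible off the poles
with
\begin{equation}\label{pole}
|D\varphi^{-1}|\le N^C/\mathrm{dist}(\cdot,\{y,z\}).
\end{equation}
Choose $b$ with $\varphi(b)$ on the equator, and $r=N^{-C}$ such that
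$\varphi(B_{2r}(b))\subset B_{1/2}(\varphi(b))$. Set
$$
X=\Sp\setminus B_r(b),\qquad Y'=\varphi^{-1}(B_{1/2}(y))\subset X\cap V .
$$

By (\ref{pole}), $\varphi(X)$ misses a ball of radius $N^{-C}$ about $\varphi(b)$.
By $(*)$ there is $\mu$ which fixes $B_{1/4}(z)$ and maps $\varphi(X)$ into
$B_{1/2}(z)$. Define
$$
\psi=\varphi^{-1}\circ\mu\circ\varphi:X\to X,
$$
with the understanding that $\psi=\id$ on the neighbourhood
$\varphi^{-1}(B_{1/4}(z))$ of $Z$. Elsewhere in $X$, the values of
$\mu\circ\varphi$ have distance at least $1/4$ from both poles. The map $\psi$
sends $Y$ to a point $y'$ and identifies no other points. Since $\varphi$ and
$\mu^{-1}$ are $N^C$-Lipschitz, $\psi(Y')\supset B_{2r'}(y')$ for some
$r'=N^{-C}$.

The map $\varphi^{-1}\circ\mu$ is $N^C$-Lipschitz on $B_{1/2}(y)$. Hence, if
$\psi(x)\notin B_{r'}(y')$, then $\varphi(x)$ has distance at least $N^{-C}$ from
$y$. By (\ref{pole}) we deduce that
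\begin{equation}\label{psi}
\|D\psi\|\le N^C\quad\hbox{a.e.\ outside }\psi^{-1}(B_{r'}(y')).
\end{equation}

By $(*)$ there is $\mu'$ which fixes $B_{r'}(y')$ and maps $X$ into $B_{2r'}(y')$.
Define
$$
G_0=\psi^{-1}\circ\mu'\circ\psi:X\to Y',
$$
with $G_0=\id$ on the neighbourhood $\psi^{-1}(B_{r'}(y'))$ of $Y$. This is an
embedding which fixes $Y$. Since $\mu'$ preserves the complement of $B_{r'}(y')$,
(\ref{psi}) gives $\|DG_0\|\le N^C$.

Finally, $X$ is a closed spherical cap, and $Y$ has distance at least $r$ from its
boundary. We can therefore parametrize $X$ radially by $\ov B_2$, with distortion
at most $N^C$, so that the image of $B_1$ contains $Y$. The composition with $G_0$
is the required map $G$.
\end{proof}

\subsection{The extension theorem}

\begin{theorem}\label{fill}
For every $M\ge1$ there is $\omega(M)<+\infty$ with the following property. Let
$h\in\wup(A_{1,6};\R^n)$ satisfy $|h-\id|\le1/4$ and $E(h,A_{1,6})\le M$. Then
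there is $u\in\wup(B_6;\R^n)$ such that
$$
u=h\ \hbox{ on }A_{4,6},\qquad|u|\le7,\qquad E(u,B_6)\le\omega(M).
$$
\end{theorem}

\begin{proof}
\emph{Step 1: nested cells.}
Apply Proposition \ref{inv} with $V=A_{3/2,11/2}$, and then Morrey's inequality.
We find that $h$ is injective on $\ov A_{2,5}$, and that this restriction and its
inverse are H\"older continuous with exponent $1-n/p$ and constant $CM$.

For $k\ge1$ let $r_k=3+1/k$. By the Jordan--Brouwer theorem the complement of
$h(\partial B_{r_k})$ has two components; let $X_k$ be the bounded one. Since
$|h-\id|\le1/4$, we have $B_{5/2}\subset X_k\subset B_{9/2}$. By connectedness,
for $x\in A_{2,5}$,
\begin{equation}\label{side}
h(x)\in X_k\iff|x|<r_k .
\end{equation}
In particular $\ov X_{k+1}\subset X_k$.

By the H\"older estimate for $h^{-1}$, the image of the sphere of radius
$(r_k+r_{k+1})/2$ has distance at least $(CMk)^{-C}$ from
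$\ov X_{k+1}\cup(\R^n\setminus X_k)$. Its winding number about the origin is one.
Mollify $h$ at a scale $(CMk)^{-C'}$, with $C'$ large, and restrict to that sphere.
The resulting map satisfies the hypotheses of Proposition \ref{cell} with
$K=\ov X_{k+1}$, $V=X_k$ and $N\le(CMk)^C$. We obtain bi-Lipschitz embeddings
$G_k$ with
\begin{equation}\label{Gk}
\ov X_{k+1}\subset G_k(B_1),\qquad G_k(\ov B_2)\subset X_k,\qquad
\|DG_k\|\le L_k:=(CMk)^C .
\end{equation}

\emph{Step 2: the collapsing maps.}
Let $\theta=1/(2q+n)$, with $q$ as in (\ref{poly}), and set
$$
\lambda_k=\exp\bigl(-(1+\theta)^{k-1}\bigr),\qquad
\delta_k=\lambda_1\cdots\lambda_{k-1}
=\exp\Bigl(-\frac{(1+\theta)^{k-1}-1}\theta\Bigr).
$$
Thus $\delta_1=1$, $\lambda_k\le1/2$ and $\lambda_k^{-1}\le3\delta_k^{-\theta}$.

Let $R_k$ be the radial homeomorphism of $\ov B_2$ which equals $\lambda_kx$ on
$B_1$, fixes $\partial B_2$, and is affine along the radii in between. Then
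$\|DR_k\|\le2/\lambda_k$. Set $\sigma_k=G_k\circ R_k\circ G_k^{-1}$, extended by
the identity to $\R^n$. This is an orientation-preserving bi-Lipschitz
homeomorphism which maps $X_k$ onto itself and fixes its complement. On $X_{k+1}$
its derivative is $\lambda_k$ times a matrix $P$ with $\|P\|\le L_k^2$.

Define $\sigma$ on $\R^n\setminus\bigcap_kX_k$ by
$$
\sigma=\sigma_1\circ\cdots\circ\sigma_k\qquad\hbox{on }\R^n\setminus X_{k+1}.
$$
These definitions are consistent, and $\sigma=\id$ outside $X_1$. Starting from a
point of $X_k$, each factor $\sigma_i$ with $i<k$ is evaluated at a point of
$X_{i+1}$. Therefore, a.e.\ on $X_k\setminus X_{k+1}$,
\begin{equation}\label{Ds}
D\sigma=\delta_kP,\qquad P\in\Mp,\qquad
\|P\|\le\Lambda_k:=\delta_k^{-\theta}(CMk)^{Ck}.
\end{equation}

In the reference configuration, let $\tau:A_{3,6}\to B_6\setminus\{0\}$ be the
radial homeomorphism which is the identity on $A_{4,6}$, maps $\partial B_{r_k}$
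onto $\partial B_{4\delta_k}$, and is affine along the radii in between. On
$A_{r_{k+1},r_k}$ its stretches lie between $\lambda_k\delta_k$ and
$8k^2\delta_k$. Enlarging $C$ if necessary, we have there
\begin{equation}\label{Dt}
D\tau=\delta_kQ,\qquad Q\in\Mp,\qquad\|Q\|\le\Lambda_k .
\end{equation}

\emph{Step 3: the energy.}
Set $u=\sigma\circ h\circ\tau^{-1}$. Then
$u\in\wup_{\rm loc}(B_6\setminus\{0\};\R^n)$, $|u|\le7$, and $u=h$ on $A_{4,6}$. By
(\ref{side}), $h$ maps $A_{r_{k+1},r_k}$ into $X_k\setminus X_{k+1}$. On that
shell the factors $\delta_k$ in (\ref{Ds}) and (\ref{Dt}) cancel, so that
$Du\circ\tau=P\,Dh\,Q^{-1}$, while $\det D\tau\le\delta_k^n\Lambda_k^n$. By
(\ref{poly}) and the choice of $\theta$,
$$
E(u,B_4)\le CM\sum_{k\ge1}\delta_k^n\Lambda_k^{2q+n}
\le CM\sum_{k\ge1}\delta_k^{\,n-1}(CMk)^{Ck}.
$$
The series converges because $\delta_k$ decays doubly exponentially, and its sum
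depends only on $M$. In particular $Du\in\lp(B_6)$. Since $u$ is bounded and
$n\ge2$, the origin is removable and $u\in\wup(B_6;\R^n)$.
\end{proof}

\section{The fundamental estimate}

We first construct the immersion of step (2). We then use it to join deformations
across a hyperplane, and finally inside a ball.

\subsection{An immersion of a perforated half-space}

Let $\T=\R^{n-1}/\Z^{n-1}$, and let $\mathcal Y$ be either $\R^n$ or
$\T\times\R$. A \emph{formal immersion} of an open set $U\subset\T\times\R$ is a
continuous map $(g,G):U\to\mathcal Y\times\Mp$. It is \emph{genuine} where $g$ is
smooth and $Dg=G$. We use two cases of the Hirsch--Gromov theorem on immersions
of open manifolds (see \cite[Section 7.2]{EM}).

\smallskip
(H1) Every formal immersion of $\T\times\R$ is homotopic to a genuine one.

\smallskip
(H2) Let $U$ be a neighbourhood of $\T\times[a,b]$, and let
$x_0\in\T\times(a,b)$. Suppose that a formal immersion of $U$ is genuine near
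$U\setminus(\T\times(a,b))$. Then on $U\setminus\{x_0\}$ it is homotopic to a
genuine one, through a homotopy which is constant near that set.

\smallskip
For $j\ge0$ and $z\in\Z^{n-1}$ consider the cells
$$
Q_{j,z}=2^{-j}\bigl((z+[-\tfrac12,\tfrac12]^{n-1})\times[\tfrac12,1]\bigr),
$$
which tile $\{0<x_n\le1\}$. Let $c_{j,z}=2^{-j}(z,3/4)$ be their centres, and let
$\rho_j=2^{-j}/30$. The ball $\ov B_{6\rho_j}(c_{j,z})$ lies in the interior of
$Q_{j,z}$. We set
$$
H_t=\{x_n>0\}\setminus\bigcup_{j,z}\ov B_{t\rho_j}(c_{j,z}),\qquad
d(x)=\min\{x_n,1\}.
$$

\begin{proposition}\label{imm}
There is a smooth map $\Pi:H_{1/2}\to\R^n$ such that $\Pi-\id$ is bounded, is
$1$-periodic in $x_\alpha$ and vanishes near $\{x_n\ge1\}$, and such that
\begin{equation}\label{Pi}
\det D\Pi>0,\qquad\|d\,D\Pi\|+d^2|D^2\Pi|\le C .
\end{equation}
\end{proposition}

\begin{proof}
Apply (H1) to the constant pair $(0,I)$. We get an immersion
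$g_0:\T\times\R\to\R^n$ whose derivative is null-homotopic in $\Mp$. The immersion
$x\mapsto g_0(2x)$ has the same property. Hence there is a formal immersion which
is given by $g_0(x)$ near $\{x_n\ge1\}$ and by $g_0(2x)$ near $\{x_n\le1/2\}$. By
(H2), there is an immersion $g_1$ of $(\T\times\R)\setminus\{(0,3/4)\}$ into
$\R^n$ with the same values near these two sets.

Regard $g_1$ as a periodic function, and define
$$
\Pi(x)=x+g_1(2^jx)\qquad\hbox{if }2^{-j-1}\le x_n\le2^{-j},\quad j\ge J .
$$
Consecutive formulas agree near their common hyperplane. On
$H_{1/2}\cap\{1/2\le x_n\le1\}$ the map $g_1$ is bounded in $C^2$, and $Dg_1$
ranges in a compact subset of $\Mp$. Choose $J\ge1$ so large that $Dg_1+tI$ also
ranges in a compact subset of $\Mp$ for $0\le t\le2^{-J}$. Since
$D\Pi(x)=2^j(Dg_1(2^jx)+2^{-j}I)$, we obtain (\ref{Pi}) for $x_n\le2^{-J}$.

Near $\{x_n=2^{-J}\}$ the formula reads $x+g_0(2^Jx)$, and by the choice of $J$ its
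derivative is null-homotopic. Hence this map can be connected to the identity near
$\{x_n\ge1\}$ by a formal immersion into $\T\times\R$, whose first component is the
identity plus a periodic $\R^n$-valued function. Apply (H2) with
$[a,b]=[2^{-J},1]$ and $x_0=(0,3/4)$, and lift the homotopy to $\R^n$. This extends
$\Pi$ to $H_{1/2}$. The bounds on the added part follow by compactness.
\end{proof}

\subsection{Joining across a hyperplane}

Fix an integer $R>2+\sup|\Pi-\id|$, and let $S=\{|x_n|<R\}$. By a \emph{unit cube}
we mean a set $z+(0,1)^n$ with $z\in\Z^n$.

\begin{proposition}\label{plane}
There are $\e_0>0$ and, for every $M\ge1$, a number $\omega_1(M)<+\infty$ with the
following property. Let $h\in\wup_{\rm loc}(S;\R^n)$ satisfy $|h-\id|\le\e_0$, and
$E(h,Q)\le M$ for all unit cubes $Q\subset S$. Then there is
$\widetilde h\in\wup_{\rm loc}(S;\R^n)$ such that
$$
\widetilde h=\id\ \hbox{ if }x_n\le0,\qquad\widetilde h=h\ \hbox{ if }x_n\ge1,
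\qquad|\widetilde h-\id|\le1,
$$
and $E(\widetilde h,Q)\le\omega_1(M)$ for all unit cubes $Q\subset S$. If $h-\id$
is $m$-periodic in $x_\alpha$ for some integer $m$, then so is $\widetilde h-\id$.
\end{proposition}

\begin{proof}
By (\ref{Pi}) and the inverse function theorem there are $c_0,c_1>0$ such that, for
every $x\in H_1$, the following holds. The map $\Pi$ is a diffeomorphism on
$B^x=B_{c_0d(x)}(x)\subset H_{1/2}$, its image contains $B_{c_1}(\Pi(x))$, and its
inverse is $Cd(x)$-Lipschitz. For $\e_0<c_1$ and $x\in H_1\cap S$ we may then
define $\widehat h(x)$ as the only point of $B^x$ with
$$
\Pi(\widehat h(x))=h(\Pi(x)).
$$
It satisfies
\begin{equation}\label{disp}
|\widehat h(x)-x|\le C\e_0\,d(x).
\end{equation}
For $\e_0$ small, it follows that $\widehat h=h$ where $x_n\ge1$, and that
$\widehat h=(\Pi|_{B^x})^{-1}\circ h\circ\Pi$ in a neighbourhood of each $x$. Hence
$\widehat h$ is locally in $\wup$, and
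$$
D\widehat h(x)=\bigl[d(x)D\Pi(\widehat h(x))\bigr]^{-1}\,Dh(\Pi(x))\,
\bigl[d(x)D\Pi(x)\bigr].
$$
By (\ref{Pi}) and (\ref{poly}) we have
$\Phi(D\widehat h)\le C\,\Phi(Dh\circ\Pi)$. The set $Q_{j,z}\cap H_1$ is covered by
a bounded number of balls $B^x$, and the image of each of them meets a bounded
number of unit cubes. A change of variables on each ball gives
\begin{equation}\label{cellen}
E(\widehat h,Q_{j,z}\cap H_1)\le C\,2^{-jn}M .
\end{equation}

We now fill the holes. By (\ref{disp}) and (\ref{cellen}), if $\e_0$ is small then
each of the maps
$$
y\mapsto\rho_j^{-1}\bigl(\widehat h(c_{j,z}+\rho_jy)-c_{j,z}\bigr),
\qquad y\in A_{1,6},
$$
satisfies the hypotheses of Theorem \ref{fill}, with $CM$ in place of $M$. We define
$\widetilde h$ in $B_{6\rho_j}(c_{j,z})$ by scaling back the extension given by that
theorem, and set $\widetilde h=\widehat h$ in the rest of $S\cap\{x_n>0\}$. We
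choose equal extensions for equal data, which preserves periodicity. Then
$|\widetilde h-\id|\le d$, and
$$
E(\widetilde h,Q_{j,z})\le C\,2^{-jn}\bigl(M+\omega(CM)\bigr).
$$
A unit cube meets at most $C2^{j(n-1)}$ cells of generation $j$, so summing over $j$
gives the energy bound. Finally, $\widetilde h-\id$ tends to zero uniformly as
$x_n\to0$, and its gradient is $p$-summable on unit cubes. Its extension by zero to
$\{x_n\le0\}$ therefore belongs to $\wup_{\rm loc}$.
\end{proof}

\subsection{Joining in a ball}

The next result takes the place of the fundamental estimate of
\cite[Section 3]{AB}.

\begin{theorem}\label{fund}
Let $F\in\Mp$ and $0<s<1$. Let $u_k\in\wup(B_1;\R^n)$ converge uniformly to $Fx$,
and suppose that for some $M$
\begin{equation}\label{dens}
\limsup_kE(u_k,K)\le M|K|\qquad\hbox{for all compact sets }K\subset\ov B_1 .
\end{equation}
Then, for $k$ large, there are $v_k\in\wup(B_1;\R^n)$ with
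\begin{equation}\label{fe}
\limsup_kE(v_k,A_{s,1})\le\bigl(M+\Phi(F)\bigr)|A_{s,1}|
\end{equation}
and with either one of the following properties, as we choose:

{\rm(i)} $v_k=u_k$ on $B_s$, and $v_k=Fx$ near $\partial B_1$;

{\rm(ii)} $v_k=Fx$ on $B_s$, and $v_k=u_k$ near $\partial B_1$.
\end{theorem}

\begin{proof}
Take a circle if $n=2$, or a torus of revolution if $n=3$, placed so that the origin
lies in the bounded component of its complement. A radial diffeomorphism moves it
into $A_{s,1}$. A tubular neighbourhood then gives a smooth embedding
$\iota:\T\times[-2,2]\to A_{s,1}$ whose image separates $\ov B_s$ from
$\partial B_1$. We let the last coordinate increase towards $B_s$ in case (i), and
towards $\partial B_1$ in case (ii). Reflecting a coordinate of $\T$ if necessary, we
may assume $\det D\iota>0$. In this proof constants may depend on $\iota$, $F$ and
$M$.

For $k$ large, the map $\iota^{-1}\circ(F^{-1}u_k)\circ\iota$ lifts to a map $h_k$ on
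$\{|x_n|<1\}$ such that $h_k-\id$ is $1$-periodic in $x_\alpha$ and tends to zero
uniformly. Fix an integer $m>R$ and consider $x\mapsto m\,h_k(x/m)$ on $S$. Modulo
the period $m$ there are finitely many unit cubes in $S$. Hence, by (\ref{dens}) and
(\ref{poly}), for $k\ge k(m)$ this map satisfies the hypotheses of Proposition
\ref{plane}, with an energy bound $M'$ which does not depend on $m$.

Apply that proposition, scale back, and undo the compositions with $\iota$ and
$F^{-1}$. We obtain a map $v_k^m$ which equals $u_k$ on one side of the layer
$L_m=\iota(\T\times[0,1/m])$ and $Fx$ on the other, as in (i) or (ii). The layer
corresponds to $m^{n-1}$ unit cubes, so that
$$
E(v_k^m,L_m)\le C\,\omega_1(M')/m .
$$
It remains to take $v_k=v_k^{m_k}$, with $m_k\to+\infty$ slowly enough.
\end{proof}

\section{Energies with a determinant constraint}

Let $\Omega\subset\R^n$ be a bounded connected open set with Lipschitz boundary. We
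consider Borel functions $W_j:\Omega\times\MM\to[0,+\infty]$ such that
\begin{equation}\label{gc}
\gamma\Phi(F)-\beta\le W_j(x,F)\le\beta\,\Phi(F),
\end{equation}
where $\gamma,\beta>0$ are fixed. On $\lp(\Omega;\R^n)$ we define
\begin{equation}\label{J}
J_j(u)=\begin{cases}\displaystyle\int_\Omega W_j(x,Du)\dx&
\hbox{if }u\in\wup(\Omega;\R^n),\\[2mm]+\infty&\hbox{otherwise.}\end{cases}
\end{equation}
For open sets $U\subset\Omega$ we also set
$$
m_j(F,U)=\inf\Bigl\{\int_UW_j(x,F+Dv)\dx:\ v\in\wup_0(U;\R^n)\Bigr\}.
$$

\begin{theorem}\label{main}
Let $n\in\{2,3\}$, let $\Phi$ be a quasiconvex growth function, and let $(W_j)$
satisfy {\rm(\ref{gc})}. Then a subsequence of $(J_j)$ $\Gamma$-converges in
$\lp(\Omega;\R^n)$ to a functional $J_0$ of the form {\rm(\ref{J})}. Its density
$W_0$ is a Borel function, satisfies {\rm(\ref{gc})}, and is continuous in
$F\in\Mp$. Along the subsequence,
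\begin{equation}\label{W0}
W_0(x,F)=\limsup_{r\to0}\liminf_j\frac{m_j(F,B_r(x))}{|B_r|}
=\limsup_{r\to0}\limsup_j\frac{m_j(F,B_r(x))}{|B_r|}.
\end{equation}
Moreover, if $J_0(u)<+\infty$, there is a recovery sequence $(u_j)$ which converges
uniformly to $u$ and is such that $u_j-u$ has compact support in $\Omega$. If $u$ is
injective in $\Omega$, then so is every $u_j$, and $u_j(\Omega)=u(\Omega)$.
\end{theorem}

\subsection{Proof of the result}

\emph{Step 1: the limit density.}
By (\ref{gc}) and the quasiconvexity of $\Phi$, for every ball $B\subset\Omega$,
\begin{equation}\label{mb}
(\gamma\Phi(F)-\beta)|B|\le m_j(F,B)\le\beta\Phi(F)|B| .
\end{equation}
We accordingly set $W_0=+\infty$ outside $\Omega\times\Mp$.

Let $F$ vary in a compact subset of $\Mp$, on which the next constants depend. If
$0<t<1$, $|F'-F|\le ct$, and $B'\subset B_{(1-t)r}(x)$ is a ball, then
\begin{equation}\label{comp}
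m_j(F,B_r(x))\le m_j(F',B')+C\,|B_r(x)\setminus B'| .
\end{equation}
To see this, take $\zeta\in C_c^\infty(B_r(x);[0,1])$ equal to $1$ on
$B_{(1-t)r}(x)$, with $|D\zeta|\le2/(tr)$. The gradient of
$y\mapsto Fy+\zeta(y)(F'-F)(y-x)$ stays in a compact subset of $\Mp$ and equals $F'$
on $B'$. Adding to this map a test function for $m_j(F',B')$ gives (\ref{comp}).

Extract a subsequence along which $m_j(F',B_r(x'))$ converges for all rational
$F'\in\Mp$, $x'$ and $r$ with $B_r(x')\subset\Omega$. For $F\in\Mp$ define
$$
W_0(x,F)=\lim_{\eta\to0}\ \sup\Bigl\{\lim_j\frac{m_j(F',B_r(x'))}{|B_r|}:\
r<\eta,\ |x'-x|<\eta r,\ |F'-F|<\eta\Bigr\},
$$
where the supremum is over rational data. It is a monotone limit of lower
semicontinuous functions, hence a Borel function.

Approximate $B_r(x)$ from inside by rational balls, and $F$ by rational matrices.
Then (\ref{comp}) shows that the last expression in (\ref{W0}) is at most
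$W_0(x,F)$. Conversely, for data as in the supremum, $\eta$ small and $t=\sqrt\eta$,
(\ref{comp}) gives
$$
m_j(F',B_r(x'))\le m_j(F,B_{(1-2t)r}(x))+Ct|B_r| .
$$
Hence $W_0(x,F)$ is at most the middle expression in (\ref{W0}). This proves
(\ref{W0}). The bounds (\ref{gc}) for $W_0$ follow from (\ref{mb}), and its
continuity in $F$ from (\ref{comp}).

\smallskip
\emph{Step 2: the lower bound.}
We use the blow-up method of Fonseca and M\"uller \cite{FM}. Let $u_j\to u$ in
$\lp$. We may pass to a subsequence along which $\liminf_jJ_j(u_j)$ is a limit, and
assume that this limit is finite. Then $u_j\to u$ uniformly and weakly in $\wup$. By
(\ref{blow}) and the weak continuity of the determinant, $\det Du>0$ a.e. We may also
assume that $W_j(x,Du_j)\dx$ and $\Phi(Du_j)\dx$ converge weakly$^*$ to finite
measures $\mu$ and $\nu$. It suffices to prove that
\begin{equation}\label{lb}
W_0(x_0,Du(x_0))\le\frac{d\mu}{dx}(x_0)\qquad\hbox{for a.e.\ }x_0\in\Omega .
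\end{equation}

At almost every $x_0$ the map $u$ is differentiable, with $F=Du(x_0)\in\Mp$, and
$\mu(\ov B_r(x_0))/|B_r|\to\frac{d\mu}{dx}(x_0)$. Moreover, the rescaled measures
$r^{-n}\nu(x_0+r\,\cdot)$ converge weakly$^*$ on $B_2$ to $M\,dy$, where
$M=\frac{d\nu}{dx}(x_0)$. Fix such a point, and choose $r_k\to0$ along which the
middle expression in (\ref{W0}) is attained. By a diagonal argument we find indices
$j_k$ such that
$$
w_k(y)=r_k^{-1}\bigl(u_{j_k}(x_0+r_ky)-u(x_0)\bigr)
$$
converges uniformly to $Fy$ on $B_2$, the measures $\Phi(Dw_k)\,dy$ converge
weakly$^*$ to $M\,dy$ on $B_2$, and
\begin{gather*}
W_0(x_0,F)\le\liminf_k\frac{m_{j_k}(F,B_{r_k}(x_0))}{|B_{r_k}|},\\
\limsup_k\frac1{|B_{r_k}|}\int_{B_{r_k}(x_0)}W_{j_k}(x,Du_{j_k})\dx
\le\frac{d\mu}{dx}(x_0).
\end{gather*}
In particular $(w_k)$ satisfies (\ref{dens}). The maps given by Theorem
\ref{fund}(i), scaled back, provide test functions for $m_{j_k}(F,B_{r_k}(x_0))$.
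Since $0\le W_j\le\beta\Phi$, we obtain
$$
W_0(x_0,F)\le\frac{d\mu}{dx}(x_0)+\beta\bigl(M+\Phi(F)\bigr)(1-s^n).
$$
Letting $s\to1$ gives (\ref{lb}).

\smallskip
\emph{Step 3: the upper bound.}
Let $J_0(u)<+\infty$, so that $E(u,\Omega)<+\infty$, and fix $\eta>0$. Almost every
$x\in\Omega$ is a point of differentiability of $u$, with $F=Du(x)\in\Mp$, and a
Lebesgue point of both $\Phi(Du)$ and $W_0(\cdot,Du)$. At such a point choose $s<1$
with $2\beta\Phi(F)(1-s^n)<\eta$.

The blow-ups of $u$ at $x$ satisfy the hypotheses of Theorem \ref{fund} with
$M=\Phi(F)$. By case (ii), there are arbitrarily small balls
$B=B_r(x)\subset\subset\Omega$ and maps $v\in\wup(B;\R^n)$ such that, with
$B'=B_{sr}(x)$,
$$
v=u\ \hbox{ near }\partial B,\qquad Dv=F\ \hbox{ on }B',\qquad
\beta E(v,B\setminus B')\le\eta|B| .
$$
For $r$ small we also have $\mathrm{diam}\,u(\ov B)\le\eta$ and, by (\ref{W0}),
$$
\limsup_jm_j(F,B')\le\int_BW_0(y,Du)\,dy+\eta|B| .
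$$

By Vitali's theorem, finitely many of these balls, with disjoint closures, cover
$\Omega$ up to a set $Z$ with $\beta E(u,Z)\le\eta$. We set $u_j=u$ on $Z$. On each
ball we let $u_j$ be the sum of $v$ and of a test function which attains $m_j(F,B')$
up to $\eta|B|$. Then
$$
\limsup_jJ_j(u_j)\le J_0(u)+\eta(1+3|\Omega|).
$$
By Remark \ref{rem}(a), $u_j(\ov B)\subset u(\ov B)$ for each ball. Hence
$|u_j-u|\le\eta$ and $u_j(\Omega)\subset u(\Omega)$.

Suppose that $u$ is injective. Since $u_j=u$ outside a compact set, the map
$u_j:\Omega\to u(\Omega)$ is proper and has degree one. By Proposition \ref{inv} it
is a homeomorphism. A diagonal argument as $\eta\to0$ concludes the proof. \qed

\subsection{Homogenization and lower semicontinuity}

\begin{theorem}\label{hom}
Let $\Phi$ be a quasiconvex growth function. Let $W:\R^n\times\MM\to[0,+\infty]$ be
a Borel function, $1$-periodic in the first variable, which satisfies
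{\rm(\ref{gc})}. Then the functionals {\rm(\ref{en})} $\Gamma$-converge as $\e\to0$
to $\int_\Omega W_{\rm hom}(Du)\dx$, with $W_{\rm hom}$ given by {\rm(\ref{whom})}.
Recovery sequences can be chosen as in Theorem {\rm\ref{main}}.
\end{theorem}

\begin{proof}
Let $\e_j\to0$ and $W_j(x,F)=W(x/\e_j,F)$, so that $m_j(F,U)$ is defined for all
bounded open sets $U$. If $\det F\le0$, no test function has finite energy, and
$W_{\rm hom}(F)=+\infty$. Let then $F\in\Mp$. Fill $U$ with grid cubes of side
$k\e_j$, and use the test function $0$ on the remainder. Since $k$ is arbitrary, we
find
$$
\limsup_jm_j(F,U)\le W_{\rm hom}(F)|U| .
$$
Given a ball $B$, take an open cube $Q\supset\ov B$ with sides parallel to the axes.
Take cubes $Q_j\supset Q$ with vertices in $\e_j\Z^n$ and $|Q_j\setminus Q|\to0$. By
(\ref{whom}) and subadditivity,
$$
W_{\rm hom}(F)|Q_j|\le m_j(F,Q_j)\le m_j(F,B)+m_j(F,Q\setminus\ov B)+o(1).
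$$
The two inequalities give $m_j(F,B)\to W_{\rm hom}(F)|B|$. By (\ref{W0}), every
subsequential $\Gamma$-limit has density $W_{\rm hom}$.
\end{proof}

When $W$ does not depend on the first variable, Theorem \ref{hom} is a relaxation
theorem. The lower semicontinuous envelope of $\int_\Omega W(Du)\dx$ then has density
(\ref{whom}), with $k=1$, and this density is not required to be polyconvex.

\begin{theorem}\label{lsc}
Let $W:\MM\to[0,+\infty]$ be such that $1+W$ is a growth function. Then
$\int_\Omega W(Du)\dx$ is sequentially weakly lower semicontinuous on
$\wup(\Omega;\R^n)$ if and only if $W$ is quasiconvex.
\end{theorem}

\begin{proof}
Necessity is proved in \cite{BM}. If $W$ is quasiconvex, apply Theorem \ref{main}
with $\Phi=1+W$ and $W_j=W$. Then $m_j(F,B)=W(F)|B|$, so that $W_0=W$, and the lower
bound is the assertion.
\end{proof}

\subsection{Convergence of minimum problems}

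Let $\phi$ have finite energy on $\Omega$, let $\Gamma_0\subset\partial\Omega$ be
non-empty, and let $L$ be a continuous linear functional on $\wup(\Omega;\R^n)$,
which represents the applied loads. Let $\mathcal A$ be the set of all
$u\in\wup(\Omega;\R^n)$ with $u=\phi$ on $\Gamma_0$. If $\phi$ is injective in
$\Omega$, we may instead take for $\mathcal A$ the set of those among these maps
which are injective in $\Omega$.

\begin{proposition}\label{min}
Along the subsequence of Theorem {\rm\ref{main}}, and with either choice of
$\mathcal A$:

{\rm(i)} $J_0-L$ attains its minimum on $\mathcal A$;

{\rm(ii)} $\inf_{\mathcal A}(J_j-L)$ converges to this minimum;

{\rm(iii)} if $u_j\in\mathcal A$ attain these infima up to $o(1)$, then a subsequence
of $(u_j)$ converges uniformly to a minimizer of $J_0-L$ on $\mathcal A$.

In particular, if $W$ is quasiconvex and $1+W$ is a growth function, then
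$\int_\Omega W(Du)\dx-L(u)$ has a minimizer on $\mathcal A$.
\end{proposition}

\begin{proof}
Let $(u_j)$ be as in (iii). By comparison with $\phi$ and by Morrey's inequality, it
is bounded in $\wup$. Any of its subsequences thus has a further subsequence which
converges, weakly and uniformly, to some $u$. We have $u\in\mathcal A$; for the second
choice of $\mathcal A$ this uses Remark \ref{rem}(b).

Let $v\in\mathcal A$ with $J_0(v)<+\infty$. The recovery sequence for $v$ given by
Theorem \ref{main} lies in $\mathcal A$ and converges weakly in $\wup$. Hence, along
the last subsequence,
$$
(J_0-L)(u)\le\liminf_j\inf_{\mathcal A}(J_j-L)
\le\limsup_j\inf_{\mathcal A}(J_j-L)\le(J_0-L)(v).
$$
This proves (i)--(iii). The final statement is the case $W_j=W$, $\Phi=1+W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} N. Ansini and A. Braides, Homogenization of oscillating boundaries and
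applications to thin films, {\it J. Anal. Math.} {\bf 83} (2001);
arXiv:math/0010011.

\bibitem{APS} D. Aruta, F. Prinari and F. Solombrino, Stochastic homogenization of
nonconvex unbounded integral functionals with generalized Orlicz growth,
arXiv:2603.29465.

\bibitem{B77} J.M. Ball, Convexity conditions and existence theorems in nonlinear
elasticity, {\it Arch. Rational Mech. Anal.} {\bf 63} (1977), 337--403.

\bibitem{B81} J.M. Ball, Global invertibility of Sobolev functions and the
interpenetration of matter, {\it Proc. Roy. Soc. Edinburgh A} {\bf 88} (1981),
315--328.

\bibitem{B02} J.M. Ball, Some open problems in elasticity, in {\it Geometry,
Mechanics, and Dynamics}, Springer, New York, 2002, 3--59.

\bibitem{BM} J.M. Ball and F. Murat, $W^{1,p}$-quasiconvexity and variational
problems for multiple integrals, {\it J. Funct. Anal.} {\bf 58} (1984), 225--253.

\bibitem{BKa} B. Bene\v sov\'a and M. Kampschulte, Gradient Young measures generated
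by quasiconformal maps in the plane, {\it SIAM J. Math. Anal.} {\bf 47} (2015),
4404--4435.

\bibitem{BKr} B. Bene\v sov\'a and M. Kru\v z\'\i k, Characterization of gradient
Young measures generated by homeomorphisms in the plane, {\it ESAIM Control Optim.
Calc. Var.} {\bf 22} (2016), 267--288.

\bibitem{Br} A. Braides, Homogenization of some almost periodic coercive functional,
{\it Rend. Accad. Naz. Sci. XL} {\bf 103} (1985), 313--322.

\bibitem{BD} A. Braides and A. Defranceschi, {\it Homogenization of Multiple
Integrals}, Oxford University Press, Oxford, 1998.

\bibitem{Bro} M. Brown, A proof of the generalized Schoenflies theorem, {\it Bull.
Amer. Math. Soc.} {\bf 66} (1960), 74--76.

\bibitem{CD} S. Conti and G. Dolzmann, On the theory of relaxation in nonlinear
elasticity with constraints on the determinant, {\it Arch. Rational Mech. Anal.}
{\bf 217} (2015), 413--437.

\bibitem{DG} M. Duerinckx and A. Gloria, Stochastic homogenization of nonconvex
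unbounded integral functionals with convex growth, {\it Arch. Rational Mech. Anal.}
{\bf 221} (2016), 1511--1584.

\bibitem{EM} Y. Eliashberg and N. Mishachev, {\it Introduction to the $h$-Principle},
Amer. Math. Soc., Providence, 2002.

\bibitem{FG} I. Fonseca and W. Gangbo, {\it Degree Theory in Analysis and
Applications}, Oxford University Press, Oxford, 1995.

\bibitem{FM} I. Fonseca and S. M\"uller, Quasi-convex integrands and lower
semicontinuity in $L^1$, {\it SIAM J. Math. Anal.} {\bf 23} (1992), 1081--1098.

\bibitem{FPP} H. de Fraysseix, J. Pach and R. Pollack, How to draw a planar graph on
a grid, {\it Combinatorica} {\bf 10} (1990), 41--51.

\bibitem{He} J. Hempel, {\it 3-Manifolds}, Princeton University Press, Princeton,
1976.

\bibitem{Ki} R.C. Kirby, Stable homeomorphisms and the annulus conjecture, {\it Ann.
of Math.} {\bf 89} (1969), 575--582.

\bibitem{KRW} K. Koumatos, F. Rindler and E. Wiedemann, Orientation-preserving Young
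measures, {\it Quart. J. Math.} {\bf 67} (2016), 439--466.

\bibitem{LK} X. Li and R.V. Kohn, The effective energy of a lattice metamaterial,
arXiv:2505.05436.

\bibitem{Ma} S. Matveev, {\it Algorithmic Topology and Classification of
3-Manifolds}, 2nd ed., Springer, Berlin, 2007.

\bibitem{Mu} S. M\"uller, Homogenization of nonconvex integral functionals and
cellular elastic materials, {\it Arch. Rational Mech. Anal.} {\bf 99} (1987),
189--212.

\bibitem{RS} M. Ruf and M. Sch\"affner, Upper bounds for the homogenization problem
in nonlinear elasticity: the incompressible case, preprint, 2024.

\bibitem{Su} D. Sullivan, Hyperbolic geometry and homeomorphisms, in {\it Geometric
Topology}, Academic Press, New York, 1979, 543--555.

\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, Lipschitz approximation and
quasiconformal extension, {\it Ann. Acad. Sci. Fenn. Ser. A I Math.} {\bf 6} (1981),
303--342.

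\end{thebibliography}
\end{document}
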